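\documentclass[11pt,oneside]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{mainthm}{Main Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\kf}{\mathfrak{k}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\ssf}{\mathfrak{s}}
\newcommand{\hol}{\mathfrak{hol}}
\DeclareMathOperator{\ad}{ad}
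\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\YM}{YM}

\title{Generic non-degeneracy of Yang--Mills connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a bumpy metrics theorem for the Yang--Mills equation on closed manifolds of dimension at least three, for every compact structure group. For a generic metric, a Yang--Mills connection is non-degenerate if and only if the flat part of its adjoint bundle has no first cohomology, provided that in dimension four this bundle has no instanton summand. Moreover, the energies of distinct such connections with full simple holonomy are algebraically independent. The proof is based on a symbol computation for the linearised stress tensor. In particular, on a simply connected manifold of dimension other than four, all critical orbits of the Yang--Mills functional are generically non-degenerate.
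\end{abstract}

\maketitle

\section{Introduction}

Ever since the work of Atiyah and Bott on surfaces~\cite{AB}, one would like to treat the Yang--Mills energy as a Morse function; see~\cite{Taubes} and~\cite[Section~1.1]{Feehan}. Above dimension two, it has not been known whether any choice of metric makes it one. The classical non-minimal solutions~\cite{SSU,SS,Parker} offer little guidance, since they were found by imposing symmetry. Where non-degeneracy was needed, it has been obtained by adding a perturbation to the functional, as in~\cite{JS}, and the critical points then no longer solve the Yang--Mills equation.

For other geometric variational problems it suffices to perturb the metric. These are the bumpy metrics theorems of Abraham and Anosov for closed geodesics~\cite{Abraham,Anosov}, and of White for minimal submanifolds~\cite{White1,White2}. The closest result in gauge theory is the generic metrics theorem of Freed and Uhlenbeck~\cite{FU}. It concerns the absolute minima in dimension four, for the groups $\mathrm{SU}(2)$ and $\mathrm{SO}(3)$. For the second-order equation we know of no earlier theorem of this kind in any dimension $n\geq3$, even for $\mathrm{SU}(2)$.

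In this paper we prove one for all $n\geq 3$ and all compact groups. Let $G$ be a compact Lie group and $P$ a principal $G$-bundle over a closed Riemannian manifold $(M,g)$. A connection $A$ on $P$ is \emph{Yang--Mills} if $d_A{*}F_A=0$, that is, if it is a critical point of
\[
\YM_g(A)=\int_M|F_A|^2\,d\mathrm{vol}_g .
\]
A \emph{Jacobi field} is an element $b\in\Omega^1(\ad P)$ of the kernel of the Hessian. We call $A$ \emph{non-degenerate} if every Jacobi field is an infinitesimal gauge transformation $d_Au$.

There are two sources of degeneracy which persist under changes of the metric. First, the centraliser of the holonomy algebra is a flat subbundle $\cf_A\subseteq\ad P$, and every closed $1$-form with values in $\cf_A$ is a Jacobi field. Second, in dimension four instantons come in families. For $n=4$, we call a parallel subbundle of $\ad P$ an \emph{instanton summand} if its curvature is non-zero and either self-dual or anti-self-dual. For $n\neq4$ there are by convention no instanton summands.

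We write $\Rc(M)$ for the space of smooth Riemannian metrics with the $C^\infty$ topology. A property is \emph{generic} if it holds on a countable intersection of open dense subsets of $\Rc(M)$.

\begin{mainthm}
Let $M$ be a closed connected manifold of dimension $n\geq3$, oriented if $n=4$. A generic metric on $M$ has the following two properties.
\begin{enumerate}
\item Let $A$ be a Yang--Mills connection without instanton summand, on any principal bundle with compact structure group. Then $A$ is non-degenerate if and only if $H^1(M;\cf_A)=0$.
\item Let $A_1,\ldots,A_k$ be Yang--Mills connections without instanton summand, with compact structure groups $G_1,\ldots,G_k$. Suppose that each $\gf_i$ is simple and equal to the holonomy algebra of $A_i$, and that no two of the adjoint bundles are isomorphic as Lie algebra bundles with connection. Then the energies $\YM_g(A_i)$, normalised by the Killing forms, are algebraically independent over $\mathbb{Q}$.
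\end{enumerate}
\end{mainthm}

\begin{rem}
In (1) the connection may be reducible, and its holonomy group may be much smaller than $G$. The conclusion covers the Jacobi fields which would enlarge the holonomy.
\end{rem}

The key idea comes from F\"urst, Hekkelman and Leimbach~\cite{FHL}, who prove that products of Laplace eigenfunctions are generically linearly independent. They observe that a pointwise relation which survives all perturbations of the metric produces a pseudodifferential operator of finite rank. Its symbol vanishes, this gives a new pointwise relation, and the argument can be repeated. We apply this mechanism to the stress tensor of a Yang--Mills field.

Symbol arguments for genericity also appear in Henry's method of rapidly oscillating solutions~\cite{Henry} and in the work of Ceki\'c and Lefeuvre~\cite{CL}. Discarding the parameters at which a universal linearisation fails to be onto, by bounding a rank from below, is Wendl's approach to Petri's condition~\cite{Wendl,DW}. Our bookkeeping of covariant derivatives is a variant of the Yang--Mills algebra of Connes and Dubois-Violette~\cite{CDV}.

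\begin{cor}\label{C:Morse}
Let $M$ be as in the Main Theorem, with finite fundamental group, and let $g$ be generic.
\begin{enumerate}
\item If $n\neq4$, every Yang--Mills connection with compact structure group is non-degenerate.
\item If $n=3$, each such bundle carries only finitely many gauge classes of Yang--Mills connections below any given energy.
\item If $n=4$ and $G$ is $\mathrm{SU}(2)$ or $\mathrm{SO}(3)$, every Yang--Mills connection which is neither self-dual nor anti-self-dual is non-degenerate.
\end{enumerate}
\end{cor}
\begin{proof}
Flat vector bundles on $M$ have no first cohomology, which gives (1). Non-degenerate orbits are isolated, and for $n=3$ the Yang--Mills connections of bounded energy form a compact set modulo gauge~\cite{Uhlenbeck,Wehrheim}. This gives (2). A non-flat parallel subbundle has rank at least two, while a non-zero element of $\mathfrak{so}(3)$ has a one-dimensional centraliser. So in (3) there is no instanton summand.
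\end{proof}

On a simply connected $4$-manifold with indefinite intersection form, part (3) and the Freed--Uhlenbeck theorem (see~\cite[Section~4.3]{DK}) together show that the $\mathrm{SU}(2)$ Yang--Mills functional is generically Morse--Bott. The present paper makes no further claim about connections with an instanton summand.

\subsection*{Outline of the proof}
The derivative of the energy with respect to the metric is the stress tensor. Sard's theorem gives non-degeneracy unless some non-trivial Jacobi field $b$ leaves the stress tensor unchanged to first order. In that case $A+\varepsilon b$ is a Yang--Mills connection for the Lie algebra $\gf\oplus\varepsilon\gf$, $\varepsilon^2=0$, and its stress tensor with respect to an indefinite invariant form $\beta$ is zero. Jacobi fields normal to the holonomy group, and relations between energies, lead to the same situation for other Lie algebras.

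The main step is therefore Theorem~\ref{T:Stress}. For $n\neq4$ it says that generically the stress tensor can only vanish if $\beta$ vanishes on the holonomy algebra. To prove it, let $\tau$ be the first non-zero tensor among the $\beta(\nabla^iF,\nabla^jF)$. It satisfies certain pointwise linear relations.
\begin{enumerate}
\item Outside a meagre set of metrics, the linearisation of these relations has finite rank. Its symbol then vanishes, so that $D\tau$ satisfies the same relations for every $D$ in an explicit family of operators. Iterating, $\tau$ lies in a subspace invariant under this family.
\item The symbols are rational in the covector, and their leading coefficients along the complex null cone have rank one. These rank one operators force the invariant subspace to be zero.
\end{enumerate}

\subsection*{Standing assumptions and notation}
Throughout, $M$ is as in the Main Theorem. The letters $G$ and $H$ denote compact Lie groups, and $K$ any Lie group; the equation $d_A{*}F_A=0$ makes sense for $K$-connections. For $n=4$, we write $\Lambda^\pm$ for the self-dual and anti-self-dual $2$-forms and $F^\pm$ for the corresponding parts of the curvature. In order to treat all dimensions at once,
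\[
\text{for }n\neq4\text{ we put }\Lambda^+=\Lambda^-=\Lambda^2\text{ and }F^+=F^-=F.
\]
In either case, $F^\pm$ is $d_A$-closed and coclosed when $A$ is Yang--Mills. If $u=(u_1,\ldots,u_n)$ are operators acting on the coefficients of a form $\omega$, then in an orthonormal frame we write $u\wedge\omega=\sum e^i\wedge u_i\omega$ and $\iota_u\omega=\sum u_i\omega(e_i,\ldots)$. Lie algebra elements act by the bracket, and $\dv_A=\iota_{\nabla}$.

\section{Preliminaries}

\subsection{A Banach space lemma}

\begin{lem}\label{L:Sard}
Let $\mathcal G$ be a Sobolev completion of the space of smooth symmetric $2$-tensors, and let $\mathcal U,\mathcal C$ be Banach spaces. Let $f$ be a smooth map from a neighbourhood of $0\in\mathcal G\times\mathcal U$ to $\mathcal C$ such that $f(0)=0$, $df(0)$ is onto, and $\partial_uf(0)$ is Fredholm. Then $0$ has a neighbourhood $\mathcal N$ such that
\[
\{\gamma\text{ smooth}:\ f(\gamma,u)=0\text{ and }\partial_uf(\gamma,u)\text{ is not onto, for some }(\gamma,u)\in\mathcal N\}
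\]
is nowhere dense in the $C^\infty$ topology.
\end{lem}
\begin{proof}
By Lyapunov--Schmidt reduction we may assume that $\mathcal U$ and $\mathcal C$ have finite dimension. Choose a finite-dimensional space $S$ of smooth tensors such that $df$ is onto on $S\oplus\mathcal U$ at $0$. The same then holds on some $\mathcal N=\Oc\times B$, with $\Oc$ open and $B$ a closed ball. The set in question is relatively closed among the smooth elements of $\Oc$, because $B$ is compact. By Sard's theorem it meets every translate of $S$ in a null set, so it has no interior.
\end{proof}

Spaces of smooth metrics and connections are second countable. Hence a subset $\Sigma$ of their product has meagre projection to $\Rc(M)$ as soon as each of its points has a neighbourhood in $\Sigma$ with nowhere dense projection. We will also use that there are only countably many compact Lie groups, finite-dimensional representations of them, and principal bundles over $M$ for them, up to isomorphism.

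\subsection{Perturbation theory}
Fix $g$. The Yang--Mills equation for the metric $g+\gamma$ reads $\dv_A(\omega_\gamma F_A)=0$, where $\omega_\gamma=*_g^{-1}*_{g+\gamma}$ and the divergence is that of $g$. The derivative of $\omega_\gamma$ at $0$ in the direction $m$ is
\[
(m\cdot F)_{ij}=\tfrac12(\tr m)F_{ij}-\sum_k(m_{ik}F_{kj}+F_{ik}m_{kj}).
\]
The linearised equation at a Yang--Mills connection $A$ is thus
\begin{equation}\label{eq:Lin}
J_Aa=\dv_A(m\cdot F),\qquad\text{where }J_Aa:=-\dv_Ad_Aa-\iota_aF.
\end{equation}
Both sides of~\eqref{eq:Lin} are divergence free for all $a$ and $m$, as one sees by linearising the identity $d_Ad_A{*}F_A=0$. The Jacobi fields form the kernel of $J_A$, and the operator
\begin{equation}\label{eq:Weitz}
L_Aa:=J_Aa-d_A\dv_Aa=-\tr\nabla^2a-2\iota_aF+\mathrm{Ric}(a)
\end{equation}
is elliptic. These formulas also define $J_A$ and $L_A$ on $1$-forms with values in any associated vector bundle.

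For an invariant symmetric bilinear form $\beta$ on $\kf$, the \emph{stress tensor} $T_\beta(A)$ is the pointwise linear form $m\mapsto\sum_{i<j}\beta(F_{ij},(m\cdot F)_{ij})$. Let $\eta$ be a complex covector, with $\eta\cdot\eta=0$ if $n=4$. Then
\begin{equation}\label{eq:Meta}
m_\eta\cdot F=\eta\wedge\iota_\eta F\qquad\text{for}\qquad m_\eta=-\eta\otimes\eta+\frac{\eta\cdot\eta}{n-4}\,g,
\end{equation}
where the last term is omitted if $n=4$. For $n=4$, the operators $F\mapsto m\cdot F$ are exactly the symmetric endomorphisms of $\Lambda^2$ which exchange $\Lambda^+$ and $\Lambda^-$. Hence $T_\beta(A)=0$ implies
\begin{equation}\label{eq:StressZero}
\sum_k\beta(F_{ik},F_{jk})=0\quad(n\neq4),\qquad\qquad\beta(F^+_{ij},F^-_{kl})=0\quad(n=4).
\end{equation}

Call a Yang--Mills $H$-connection \emph{transverse} if every Jacobi field $b$ satisfying $\langle d_Ab,m\cdot F\rangle\equiv0$ for all $m$ is of the form $d_Au$.

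\begin{lem}\label{L:Families}
Fix a principal $H$-bundle.
\begin{enumerate}
\item For generic $g$, every transverse Yang--Mills connection is non-degenerate.
\item There are countably many families $(A(g))_{g\in\Oc}$ of non-degenerate Yang--Mills connections, with $\Oc\subseteq\Rc(M)$ open and $A(g)$ depending smoothly on $g$ in a high Sobolev norm, which up to gauge contain every non-degenerate Yang--Mills connection of every metric.
\end{enumerate}
\end{lem}
\begin{proof}
Let $A$ be Yang--Mills for $g$. Every nearby connection is gauge equivalent to $A+a$ with $a$ small and in the slice $\ker\dv_A$. For such $a$, the slice and the image of $d_{A+a}$ together span all $1$-forms. Put
\[
f(\gamma,a)=\Pi\dv_{A+a}(\omega_\gamma F_{A+a}),
\]
with $\Pi$ the $L^2$-projection to the slice. Up to a constant, this is the gradient of $\YM_{g+\gamma}$ along the slice. So $f$ vanishes exactly at the Yang--Mills connections, and these are non-degenerate when the index zero operator $\partial_af$ is onto. The cokernel of $\partial_af(0)$ consists of the Jacobi fields $b$ in the slice, and $\partial_\gamma f(0)m$ pairs with $b$ to $-\int\langle d_Ab,m\cdot F\rangle$. Thus $df(0)$ is onto if $A$ is transverse, and Lemma~\ref{L:Sard} gives (1). The implicit function theorem, elliptic regularity and second countability give (2).
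\end{proof}

\subsection{Holonomy lemmas}
For a $K$-connection $A$, let $\hol(A)$ and $\hol^\pm(A)$ be the smallest parallel subbundles of $\ad P$ containing the values of $F$ and of $F^\pm$. We identify them with their fibres at a base point. By the Ambrose--Singer theorem $\hol(A)$ is the holonomy algebra, and $\hol^\pm(A)$ are ideals in it. The next proof adapts the use of the Agmon--Nirenberg method~\cite{AN} in~\cite[Section~4.3]{DK}.

\begin{lem}\label{L:UC}
Let $A$ be a Yang--Mills $K$-connection. On an open dense subset of $M$, the bundle $\hol^\pm(A)$ is spanned pointwise by the components of $\nabla^jF^\pm$, $j\geq0$.
\end{lem}
\begin{proof}
Let $\rho$ be smaller than the injectivity radius. We first claim that the holonomy algebra of the ball $B(y,r)$ is independent of $r\in(0,\rho]$. Use the radial gauge centred at $y$. We must show that if $A$ takes values in a subalgebra $\lf$ near $y$, then it does so on $B(y,\rho)$.

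Let $\alpha$ and $dr\wedge E+B$ be the images of $A$ and $F$ in $\kf/\lf$, with $\alpha,E,B$ viewed as $r$-dependent forms on the sphere. Fix an inner product on $\kf/\lf$ and use the $L^2$-norms of the geodesic spheres. Modulo $\lf$, brackets of components of $A$ and $F$ are bounded by a multiple of $|\alpha|+|E|+|B|$. For $r$ away from $0$, the Bianchi identity, the Yang--Mills equation and $\alpha'=E$ therefore give, for $u=(E,B,\alpha)$,
\[
u'=Lu+O(\|u\|),\qquad L(E,B,\alpha):=(d^*B,dE,0).
\]
Suppose that $u(r_0)=0$ and $u\neq0$ on $(r_0,r_1]$, with $r_0>0$. Put $\nu=\langle Lu,u\rangle/\|u\|^2$ and $w=Lu-\nu u$, so that $w\perp u$. The operator $L$ is symmetric, and $\langle Lu,u\rangle=2\langle dE,B\rangle$ has derivative $2\langle Lu,u'\rangle+O(\|Lu\|\|u\|)$. It follows that
\[
\|u\|^2\nu'=2\|w\|^2+O\big(\|w\|\|u\|+|\nu|\|u\|^2\big),\qquad\text{so}\qquad\nu'\geq-C(1+|\nu|).
\]
Hence $\nu$ is bounded above on $(r_0,r_1]$, and so is $(\log\|u\|)'=\nu+O(1)$. This contradicts $u(r_0)=0$, and the claim follows.

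If $y$ and $y'$ are close, a small ball about either lies in the $\rho$-ball about the other. So the holonomy algebras of small balls form a parallel subbundle, which must be $\hol(A)$.

Now consider the pointwise span of the $\nabla^jF^\pm$. Its dimension is lower semicontinuous, hence locally constant on an open dense set. On a small ball in this set the span is a parallel subbundle, and is therefore invariant under $\hol(A)$. So it extends to a parallel subbundle over the universal cover. The image of $F^\pm$ in the quotient bundle is closed, coclosed, and zero on a ball. It vanishes identically by Aronszajn's unique continuation theorem~\cite{Aronszajn}.
\end{proof}

\begin{lem}\label{L:Affine}
Let $A$ be an $H$-connection, and let $W$ be an orthogonal representation of $H$ in which neither $\hol^+(A)$ nor $\hol^-(A)$ annihilates a non-zero vector. For $b\in\Omega^1(W)$, regard $(A,b)$ as a connection for $H\ltimes W$, and put $W_1=\hol(A,b)\cap W$. Then $W_1\subseteq\hol^+(A,b)\cap\hol^-(A,b)$. If $W_1=0$, then $b$ is $d_A$-exact.
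\end{lem}
\begin{proof}
The ideal $\hol^\pm(A,b)$ projects onto $\hol^\pm(A)$, so it contains $\hol^\pm(A)W_1$. This equals $W_1$, since its orthogonal complement in $W_1$ is annihilated by $\hol^\pm(A)$.

If $W_1=0$, then $\hol(A,b)$ is the graph of a cocycle $\hol(A)\to W$. The Casimir operator of $\hol(A)$ is invertible on $W$, so this cocycle is the coboundary of a unique vector. Thus $\hol(A,b)$ fixes exactly one point of the affine space $W$. The holonomy group normalises its Lie algebra, so it fixes this point too. We obtain a section $w$ with $d_Aw+b=0$.
\end{proof}

\section{Main proof}

The proof is a chain of four genericity statements:
\begin{enumerate}
\item stress tensors do not vanish, except for trivial reasons;
\item the connections in question are non-degenerate for the closure of their holonomy group;
\item they remain non-degenerate for any larger group, up to flat directions;
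\item their energies satisfy no polynomial relation.
\end{enumerate}
Almost all of the work lies in the first.

\subsection{Non-vanishing of stress tensors}

\begin{thm}\label{T:Stress}
Let $K$ be a Lie group and $P$ a principal $K$-bundle over $M$. For generic $g$ the following holds. If $A$ is a Yang--Mills connection on $P$, and $\beta$ is an invariant symmetric bilinear form on $\kf$ with $T_\beta(A)=0$, then
\[
\beta\big(\hol^+(A),\hol^-(A)\big)=0.
\]
\end{thm}

We begin by encoding the derivatives of the curvature as words. Give $\C^n$ its standard bilinear form, and identify it with its dual. Let $\Ac$ be the free associative algebra on $e_1,\ldots,e_n$. Let $\nf\subseteq\Ac$ be the part of degree at least $2$ of the free Lie algebra on these letters. Put
\[
\Bc=\Ac\otimes\Lambda^2\C^n,\qquad\Bc^\pm=\Ac\otimes\Lambda^\pm.
\]
These are graded left $\Ac$-modules, with $\Lambda^2$ in degree $2$. Subscripts denote degrees. There is a surjection
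\[
\pi:\Bc\to\nf,\qquad\pi(e_{i_1}\cdots e_{i_j}\otimes e_a\wedge e_b)=[e_{i_1},[\ldots,[e_{i_j},[e_a,e_b]]\ldots]].
\]
Let $\Kc^\pm\subseteq\Bc$ be the submodule generated by $(\Lambda^\pm)^\perp\subseteq\Bc_2$ and by the elements
\begin{equation}\label{eq:Relations}
\sum_{\text{cyclic}}e_a\otimes e_b\wedge e_c,\qquad\sum_ae_a\otimes e_a\wedge e_b,\qquad\pi(x)y+\pi(y)x\quad(x,y\in\Bc^\pm).
\end{equation}
Fix $N\geq4$. Let $Y_0$ be the finite-dimensional space of bilinear forms $\tau$ on $\Bc$, supported in total degree $N$, such that:
\begin{enumerate}
\item[(a)] $\tau(\Kc^+,\cdot)=0$ and $\tau(\cdot,\Kc^-)=0$;
\item[(b)] $\tau(e_ix,y)+\tau(x,e_iy)=0$ for all $i,x,y$;
\item[(c)] $\tau$ is symmetric if $n\neq4$;
\item[(d)] if $N=4$, then $\sum_k\tau(e_i\wedge e_k,e_j\wedge e_k)=0$ for $n\neq4$, and $\tau=0$ for $n=4$.
\end{enumerate}
Fix an auxiliary connection on $TM$, and consider the gauge invariant tensors
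\[
\tau_N(g,A,\beta)=\bigoplus_{i+j=N-4}\beta(\nabla^iF^+,\nabla^jF^-).
\]
In a frame at a point, $\tau_N$ is a bilinear form of degree $N$ on $\Bc$. Frames will be orthonormal, and oriented if $n=4$.

Let $A$ be Yang--Mills. Choose a local trivialisation, and coordinates $z$ centred at a point $o$ which induce such a frame at $o$. Let $e_i$ act on $\kf$-valued functions as $\nabla_i=\partial_i+\ad A_i$. The Lie algebra homomorphism $e_i\mapsto\partial_i+A_i$ sends $v\in\nf$ to a $\kf$-valued function $\ev(v)$, and $v$ acts as $\ad\ev(v)$. Let $\ev^\pm$ be the $\Ac$-module map on $\Bc$ with $\ev^\pm(e_a\wedge e_b)=F^\pm_{ab}$. Everything is complexified.

Let $\Vc_j$ be the $C^\infty$-span of $\ev(\nf_{\leq j})$, and put
\[
\Wc_j=\Vc_{j-1}+I_o\Vc_j,
\]
where $I_o$ is the ideal of functions vanishing at $o$. Define $\Vc_j^\pm$ and $\Wc_j^\pm$ in the same way from $\ev^\pm(\Bc_{\leq j})$. The operators $\nabla_i$ raise the index of each of these spaces by one. Also $[\Vc_i,\Vc^\pm_j]\subseteq\Vc^\pm_{i+j}$, and the bracket lies in $\Wc^\pm_{i+j}$ if a factor lies in $\Wc_i$ or $\Wc^\pm_j$. The same holds without the superscripts.

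\begin{lem}\label{L:Y0}
If $T_\beta(A)=0$ and $\tau_j\equiv0$ for $j<N$, then $\tau_N(o)\in Y_0$.
\end{lem}
\begin{proof}
By hypothesis $\beta(\Vc_i^+,\Vc_j^-)=0$ for $i+j<N$. Hence $\tau_N(o)(x,y)=\beta(\ev^+x,\ev^-y)(o)$, and this depends only on the classes of $\ev^+x$ and $\ev^-y$ modulo $\Wc^+$ and $\Wc^-$ in their degrees.

For (a) we check that $\ev^\pm$ maps the generators of $\Kc^\pm$ into $\Wc^\pm$. For $(\Lambda^\pm)^\perp$ this holds because the projection to $\Lambda^\pm$ is the standard one at $o$. For the first two types in~\eqref{eq:Relations} it holds because $F^\pm$ is closed and coclosed. For the third, note that $\ev(\pi x)-\ev^\pm(x)\in\Wc_j$ for $x\in\Bc_j^\pm$, and use the antisymmetry of the bracket. Differentiating $\beta(\ev^+x,\ev^-y)\equiv0$ in total degree $N-1$ gives (b). Property (c) is clear, and (d) is~\eqref{eq:StressZero}.
\end{proof}

Next we define the operators which will turn out to be the symbols. Let $m$ be a complex symmetric matrix, and let $\zeta\in\C^n$ with $q:=\zeta\cdot\zeta\neq0$. Let $\hat F$ be the tautological $\Bc_2$-valued $2$-form, $\hat F_{ab}=e_a\wedge e_b$. Put $s_2=\iota_\zeta(m\cdot\hat F)$, $s_3=\iota_e(m\cdot\hat F)$ and $s_j=0$ for $j\geq4$. Define $\nf_j$-valued $1$-forms $\hat a_j$ and $\Bc_j$-valued $2$-forms $\hat\varphi_j$, zero for $j<2$, by
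\begin{align}
-q\,\hat a_j&=2(\zeta\cdot e)\hat a_{j-1}+(e\cdot e)\hat a_{j-2}+2\iota_{\hat a_{j-2}}\pi\hat F+\pi s_j,\label{eq:RecA}\\
-q\,\hat\varphi_j&=\iota_\zeta\big(e\wedge\hat\varphi_{j-1}+\hat a_{j-2}\wedge\hat F\big)+\zeta\wedge\big(\iota_e\hat\varphi_{j-1}+\iota_{\hat a_{j-2}}\hat F+s_j\big).\label{eq:RecPhi}
\end{align}
In~\eqref{eq:RecA} the action on $\nf$ is the adjoint one. Form the formal sums $\hat a=\sum\hat a_j$ and $\hat\varphi=\sum\hat\varphi_j$. Define $\delta$ on $\Bc$ by
\[
\delta(e_a\wedge e_b)=\hat\varphi_{ab},\qquad\delta(e_ix)=(\zeta_i+e_i)\delta x+\hat a(e_i)x.
\]
Define $\delta v$, for $v\in\nf$, by means of the algebra homomorphism
\[
e_i\mapsto\begin{pmatrix}e_i&0\\ \hat a(e_i)&\zeta_i+e_i\end{pmatrix},\qquad\text{under which}\qquad v\mapsto\begin{pmatrix}v&0\\ \delta v&v\end{pmatrix}.
\]
Explicitly, $\delta[e_a,e_b]=((\zeta+e)\wedge\hat a)_{ab}$ and $\delta[e_i,v]=\zeta_i\delta v+[e_i,\delta v]+[\hat a(e_i),v]$.

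Let $D=D_{\zeta,m}$ be the degree-preserving part of $\delta$, acting on both $\nf$ and $\Bc$. The matrices above preserve the graph of $\delta$ on $\Bc$, so
\begin{equation}\label{eq:Leibniz}
D(vx)=(Dv)x+v(Dx),\qquad v\in\nf,\ x\in\Bc.
\end{equation}
We let $D$ act on bilinear forms by $(D\tau)(x,y)=\tau(Dx,y)+\tau(x,Dy)$.

\begin{lem}\label{L:Symbol}
Suppose that $\tau_j\equiv0$ for $j<N$. Let $\zeta=i\xi$ with $0\neq\xi\in\R^n$. Let $m(z)$ be a symmetric tensor compactly supported in the chart, and put $m_h=e^{\zeta\cdot z/h}m(z)$. For every $s$ there are $1$-forms $a_h$ such that, as $h\to0$:
\begin{enumerate}
\item $L_Aa_h-\dv_A(m_h\cdot F)\to0$ in the Sobolev space $H^s$;
\item the derivative of $\tau_N$ in the direction $(m_h,a_h)$ is $e^{\zeta\cdot z/h}\sigma(z)+O(h)$ uniformly, where $\sigma$ is smooth and $\sigma(o)=D_{\zeta,m(o)}\tau_N(o)$.
\end{enumerate}
\end{lem}
\begin{proof}
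Say that a formal series $u=e^{\zeta\cdot z/h}\sum_{j\geq2}h^{j-l}u_j$ has \emph{weight} $l$ and \emph{model} $\hat u=\sum\hat u_j$, with $\hat u_j\in\nf_j$, if $u_j\in\ev(\hat u_j)+\Wc_j$ for all $j$. We use the same words for $\Bc$, $\ev^\pm$ and $\Wc^\pm$. The following rules are immediate for such a series.
\begin{itemize}
\item The series $\nabla_iu$ has weight $l+1$ and model $(\zeta_i+e_i)\hat u$.
\item Multiplication by a function multiplies the model by the value of that function at $o$.
\item The series $u$ also has weight $l+1$, with model $0$.
\item If $\hat u$ is $\nf$-valued and $x\in\Bc_k$, then $[u,\ev^\pm x]$ has weight $l+k$ and model $\hat ux$. The same holds for $[u,\ev v]$ with $v\in\nf_k$, the model being $[\hat u,v]$.
\end{itemize}
By the third rule, terms involving Christoffel symbols or the curvature of $g$ do not contribute to models.

Solve $L_Aa=\dv_A(m_h\cdot F)$ by a formal series $a=e^{\zeta\cdot z/h}\sum_{j\geq2}h^{j-1}a_j$. The equation expresses $|\xi|_g^2\,a_j$ through $a_{j-1}$, $a_{j-2}$ and the source. By~\eqref{eq:Weitz} and the rules, this recursion is~\eqref{eq:RecA} modulo $\Wc_j$. So $a$ has weight $1$ and model $\hat a$, and its coefficients are supported in the support of $m$. Taking the divergence of the equation gives $\dv_Ad_A(\dv_Aa)=0$. The lowest non-zero coefficient of $\dv_Aa$ would be annihilated by $|\xi|_g^2$, so $\dv_Aa=0$. Thus $a$ solves~\eqref{eq:Lin} formally.

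Let $\varphi=e^{\zeta\cdot z/h}\sum_{j\geq2}h^{j-2}\varphi_j$ be the derivative of $F^\pm$ in the direction $(m_h,a)$. For every metric and connection, $d_AF^\pm$ and $d_A{*}F^\pm$ are zero or constant multiples of $d_A{*}F$. Hence
\[
d_A\varphi+a\wedge F^\pm=0,\qquad\dv_A(\varphi+m_h\cdot F^\pm)+\iota_aF^\pm=0.
\]
These equations express $\zeta\wedge\varphi_j$ and $\iota_\zeta\varphi_j$ through earlier terms. Since $\iota_\zeta(\zeta\wedge\varphi_j)+\zeta\wedge\iota_\zeta\varphi_j=-|\xi|_g^2\varphi_j$, induction shows that $\varphi_j\in\Vc^\pm_j$ and that~\eqref{eq:RecPhi} holds modulo $\Wc_j^\pm$. So $\varphi$ has weight $2$ and model $\hat\varphi$. By the rules, for $x\in\Bc_l$ the derivative of $\ev^\pm x$ has weight $l$ and model $\delta x$.

Now let $x\in\Bc_l$ and $y\in\Bc_k$, and let $u$ be the derivative of $\ev^+x$. Then $\beta(u_j,\ev^-y)\equiv0$ for $j+k<N$. So $\beta(u,\ev^-y)$ is $O(h)$ if $l+k<N$. If $l+k=N$, it starts at order $h^0$, with a coefficient whose value at $o$ is $\tau_N(o)(Dx,y)$. The second argument is treated in the same way. The components of $\tau_N$ differ from the functions $\beta(\ev^+x,\ev^-y)$ of degree $N$ by fixed smooth combinations of those of lower degree. The lemma follows on taking for $a_h$ a sufficiently long partial sum of $a$.
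\end{proof}

Let $\Dc$ be the complex span of the differences
\[
D_{i\xi,m}-D_{i\xi',m},\qquad\xi,\xi'\in\R^n\setminus\{0\},\quad m\text{ real symmetric}.
\]
This space is invariant under $\mathrm{O}(n)$, and its elements satisfy~\eqref{eq:Leibniz}. We now find some very simple elements in it.

Let $\Xc^\pm$ be the set of pairs $\alpha=(\zeta,\eta)$ in $\C^n$ with $\zeta\cdot\zeta=\zeta\cdot\eta=0$ and $0\neq\zeta\wedge\eta\in\Lambda^\pm$. For $n=4$ and null $\zeta\neq0$, the space $\zeta^\perp$ is spanned by $\zeta$ and two null vectors $\eta_\pm$ with $\zeta\wedge\eta_\pm\in\Lambda^\pm$; in particular $\eta\cdot\eta=0$ on $\Xc^\pm$. In all dimensions $\Xc^\pm$ is Zariski open in a vector bundle over the punctured null cone, so it is an irreducible variety. Put
\[
p^J_\alpha=(\zeta\cdot e)^{J-2}\otimes\zeta\wedge\eta\in\Bc_J^\pm,\qquad\lambda_\alpha(e_{i_1}\cdots e_{i_j}\otimes\sigma)=\zeta_{i_1}\cdots\zeta_{i_j}\langle\zeta\wedge\eta,\sigma\rangle.
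\]
The number $\lambda_\alpha(p^J_{\alpha'})$ is symmetric in $\alpha,\alpha'$, and positive for $\alpha'=\bar\alpha$. For each $\alpha\in\Xc^\pm$ it is therefore non-zero on an open dense set of $\alpha'\in\Xc^\pm$.

\begin{lem}\label{L:RankOne}
For every $J\geq2$ and $\alpha\in\Xc^\pm$ there is $Z_\alpha\in\Dc$ which vanishes on $\nf_{<J}$ and $\Bc_{<J}$, and satisfies
\[
Z_\alpha x=\lambda_\alpha(x)\,p^J_\alpha,\qquad Z_\alpha\pi x=\lambda_\alpha(x)\,\pi p^J_\alpha,\qquad x\in\Bc_J.
\]
\end{lem}
\begin{proof}
Write $\alpha=(\zeta_0,\eta)$ and take $m=m_\eta$ from~\eqref{eq:Meta}. By induction, $q^{j-1}\hat a_j$ and $q^{j-1}\hat\varphi_j$ are polynomial in $\zeta$. At $\zeta=\zeta_0$ we have $s_2=\eta\otimes p_\alpha^2$. For $j\geq 3$, only the terms with index $j-1$ in~\eqref{eq:RecA} and~\eqref{eq:RecPhi} contribute to the values of these polynomials at $\zeta_0$. There
\[
\iota_\zeta(e^i\wedge\zeta\wedge\eta)=\zeta\wedge(\zeta\wedge\eta)(e_i,\cdot)=\zeta_i\,\zeta\wedge\eta,
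\]
so the values are
\[
-(-2)^{j-2}\,\eta\otimes\pi p^j_\alpha\qquad\text{and}\qquad-(-2)^{j-2}\,(\zeta_0\wedge\eta)\otimes p^j_\alpha.
\]
In degree $l$, the operator $D_{\zeta,m}$ involves only the $\hat a_j$ and $\hat\varphi_j$ with $j\leq l$. For $x=e_{i_1}\cdots e_{i_{l-2}}\otimes\sigma$, the only terms of $Dx$ and $D\pi x$ with $j=l$ are $\zeta_{i_1}\cdots\zeta_{i_{l-2}}$ times $\hat\varphi_l(\sigma)$ and $(\zeta\wedge\hat a_l)(\sigma)$ respectively. Hence, in degrees at most $J$, the operator $q^{J-1}(D_{\zeta,m}-D_{i\xi',m})$ tends as $\zeta\to\zeta_0$ to $-(-2)^{J-2}$ times the required one.

The restrictions of the elements of $\Dc$ to degrees at most $J$ form a finite-dimensional vector space. Since $i\R^n$ is Zariski dense, this space contains the restriction of $D_{\zeta,m}-D_{i\xi',m}$ for all non-null $\zeta$. So it contains the limit.
\end{proof}

\begin{lem}\label{L:Span}
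Let $C_J^\pm$ be the span of the $p^J_\alpha$ with $\alpha\in\Xc^\pm$. Then $\Bc_J=C^\pm_J+\Kc^\pm_J+(\nf\Bc)_J$. In particular, $C_2^\pm=\Lambda^\pm$.
\end{lem}
\begin{proof}
We have $\Bc/\nf\Bc=\mathrm{Sym}(\C^n)\otimes\Lambda^2$. A functional annihilating the right-hand side is thus a closed and coclosed $\Lambda^\pm$-valued form $\omega(z)$, homogeneous polynomial of degree $j=J-2$, with $\omega(\zeta)(\zeta,\eta)=0$ on $\Xc^\pm$. The last equation then holds for all $\eta\in\zeta^\perp$; for $n=4$ this uses $\Lambda^+\perp\Lambda^-$. So $a=\iota_z\omega$ satisfies $z\wedge a=0$ on the null cone.

The coefficients of $\omega$ and $a$ are harmonic, and $da=(j+2)\omega$. With $\Delta=\sum\partial_i^2$ we get $\Delta(z\wedge a)=2(j+2)\omega$ and $\Delta((z\cdot z)\omega)=(2n+4j)\omega$. Hence
\[
z\wedge a-c\,(z\cdot z)\,\omega,\qquad c=\frac{j+2}{n+2j},
\]
is harmonic and divisible by $z\cdot z$, so it is zero. Contracting with $z$ gives $a=ca$. Since $n\geq3$ we have $c\neq1$, so $a=0$ and $\omega=0$.
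\end{proof}

The next lemma is the algebraic core of the paper.

\begin{lem}\label{L:Algebra}
The only $\Dc$-invariant subspace $Y\subseteq Y_0$ is $0$.
\end{lem}
\begin{proof}
Suppose first that $N=4$, so that we may assume $n\neq4$. Take $J=2$ in Lemma~\ref{L:RankOne} and write $p_\alpha=p^2_\alpha$. Since $\lambda_\alpha(p_\alpha)=0$, we have $Z_\alpha^2\tau=2\tau(p_\alpha,p_\alpha)\lambda_\alpha\otimes\lambda_\alpha$. Condition (d) for this form reads $\tau(p_\alpha,p_\alpha)(\eta\cdot\eta)\zeta_i\zeta_j=0$. By density, $\tau(p_\alpha,p_\alpha)=0$ for all $\alpha$ and all $\tau\in Y$. Applied to $Z_{\alpha'}\tau$, this gives $\lambda_{\alpha'}(p_\alpha)\tau(p_{\alpha'},p_\alpha)=0$. So $\tau=0$ by density and Lemma~\ref{L:Span}.

Now let $N\geq5$ and suppose that $Y\neq0$. Condition (b) moves letters from one argument to the other. Hence
\begin{equation}\label{eq:Shift}
\text{an element of $Y_0$ which vanishes on one $\Bc_i\times\Bc_{N-i}$, $2\leq i\leq N-2$, is zero.}
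\end{equation}
Let $R^+$ be the set of $x$ with $\tau(x,\cdot)=0$ for all $\tau\in Y$, and $R^-$ the set of $y$ with $\tau(\cdot,y)=0$ for all $\tau\in Y$. Each $R^\pm$ is a proper graded $\Dc$-invariant submodule of $\Bc$, which contains $\Kc^\pm$ and all degrees above $N-2$. As $\Bc_2$ generates $\Bc$, we have $C_2^\pm\not\subseteq R^\pm$.

Let $J$ be maximal such that $C_J^+\not\subseteq R^+$ or $C_J^-\not\subseteq R^-$. By symmetry we assume the former. Lemma~\ref{L:Span} gives
\begin{equation}\label{eq:Decomposable}
\Bc_l=R^+_l+(\nf\Bc)_l=R^-_l+(\nf\Bc)_l,\qquad l>J.
\end{equation}
If $J=2$, then $\Bc_3\subseteq R^+$, contradicting~\eqref{eq:Shift}. So $J\geq3$. Write $C=C_J^+$, $p_\alpha=p_\alpha^J$, and $\equiv$ for congruence modulo $R^+$. For $\alpha=(\zeta,\eta)\in\Xc^+$, let $Z_\alpha$ be given by Lemma~\ref{L:RankOne} for this $J$. By~\eqref{eq:Leibniz} it annihilates $(\nf\Bc)_{J+1}$, so
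\begin{equation}\label{eq:Kill}
Z_\alpha\Bc_{J+1}\equiv0.
\end{equation}
We show in three steps that $\nf C\equiv0$, and then derive a contradiction.

\emph{Step 1: $\nf_2C\equiv0$.} If $v\in\nf$ and $x\in\Bc$ have total degree $J+1$, then
\[
Z_\alpha(e_ivx)=(Z_\alpha[e_i,v])x+vZ_\alpha(e_ix).
\]
Since $\lambda_\alpha(e_i\,\cdot)=\zeta_i\lambda_\alpha$, this is $\zeta_i$ times an element independent of $i$. By~\eqref{eq:Decomposable}, for each $y\in\Bc_{J+1}$ there is thus an element $w(y)$ with $Z_\alpha(e_iy)\equiv\zeta_iw(y)$ for all $i$. Choose $x\in\Bc_J$ with $\lambda_\alpha(x)=1$. Then
\[
[e_i,e_j]p_\alpha=Z_\alpha(e_ie_jx-e_je_ix)\equiv\zeta_iw(e_jx)-\zeta_jw(e_ix).
\]
So $vp_\alpha\equiv0$ for $v\in[\zeta^\perp,\zeta^\perp]$. Applying $Z_{\alpha'}$ gives $\lambda_{\alpha'}(p_\alpha)vp_{\alpha'}\equiv0$, and so $vC\equiv0$ by density. As $\zeta$ varies these $v$ span $\nf_2$, because $C_2^++C_2^-=\Lambda^2$.

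\emph{Step 2: $\nf_lC\equiv0$ for $3\leq l\leq J$.} We use induction on $l$. For $v\in\nf_{l-1}$ and $c\in C$ we have $0\equiv e_ivc=[e_i,v]c+ve_ic$. Apply $Z_\alpha$, and use $Z_\alpha v=0$ and~\eqref{eq:Kill}. The elements $[e_i,v]$ span $\nf_l$, so
\[
(Z_\alpha u)c+\lambda_\alpha(c)\,up_\alpha\equiv0,\qquad u\in\nf_l.
\]
Choose $c$ with $\lambda_\alpha(c)=1$. If $l<J$, we get $up_\alpha\equiv0$. If $l=J$, we get an element $w_\alpha$ with $\pi(x)p_\alpha\equiv\lambda_\alpha(x)w_\alpha$ for all $x\in\Bc_J$. The third relation in~\eqref{eq:Relations}, for $p_\alpha$ and $p_{\alpha'}$, then gives
\[
\lambda_\alpha(p_{\alpha'})(w_\alpha+w_{\alpha'})\equiv0.
\]
Every $\alpha$ belongs to a triple in $\Xc^+$ whose three mutual pairings are non-zero. Hence $w_\alpha\equiv0$.

\emph{Step 3: $\nf_lC\equiv0$ for $l>J$.} The module $\Bc$ is the direct sum of $\Bc^\pm$ and $\Ac\otimes(\Lambda^\pm)^\perp\subseteq R^\pm$, and $\Bc=\Bc^++\Bc^-$. So~\eqref{eq:Decomposable} gives
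\[
\nf_l=\pi(R^+_l\cap\Bc^+)+\pi(R^-_l\cap\Bc^-)+[\nf,\nf]_l.
\]
The last summand maps $C$ into $R^+$ by induction. For $r\in R^\pm\cap\Bc^\pm$, the third relation in~\eqref{eq:Relations} shows that $\pi(r)\Bc\subseteq R^\pm$. This deals with the first summand. It also deals with the second, because $\tau(\pi(r)c,y)=-\tau(c,\pi(r)y)$ by (b).

\emph{Step 4: the contradiction.} By (b) we now have $\tau(C,\nf\Bc)=0$ for all $\tau\in Y$. Since $C\not\subseteq R^+$, equation~\eqref{eq:Decomposable} shows that $k=N-J$ satisfies $2\leq k\leq J$. Fix $\tau\in Y$ and $\alpha\in\Xc^+$.

If $k\geq3$, then $Z_\alpha\tau$ vanishes on $\Bc_{J+1}\times\Bc_{k-1}$ by~\eqref{eq:Kill}. If $k=2$ and $J\geq4$, it vanishes on $\Bc_{J-1}\times\Bc_3$. In both cases $Z_\alpha\tau=0$ by~\eqref{eq:Shift}. Evaluate this on $\Bc_J\times\Bc_k$. For $k<J$ it gives $\tau(p_\alpha,\cdot)=0$. For $k=J$ it gives
\begin{equation}\label{eq:Last}
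\lambda_\alpha(x)\tau(p_\alpha,y)+\lambda_\alpha(y)\tau(x,p_\alpha)=0,\qquad x,y\in\Bc_k.
\end{equation}
In the remaining case $k=2$, $J=3$, equation~\eqref{eq:Last} follows from condition (b) for $Z_\alpha\tau$.

Finally,~\eqref{eq:Last} also implies $\tau(p_\alpha,\cdot)=0$. For $n=4$ its second term vanishes, as $\Bc^+\subseteq\Kc^-$. For $n\neq4$, put $x=y$ and use (c) and $\lambda_\alpha\neq0$. Thus $C\subseteq R^+$ in every case, contrary to the choice of $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Stress}]
For each $N$, define
\[
Y_{k+1}=\{\tau\in Y_k:\ D\tau\in Y_k\text{ for all }D\in\Dc\}.
\]
This chain stabilises, and by Lemma~\ref{L:Algebra} it ends at $0$. Each $Y_k$ is invariant under changes of frame. It therefore defines a subbundle $Y_k^g$ of the complexified tensor bundle, which depends smoothly and pointwise on $g$.

Let $\Sigma_{N,k}$ be the set of triples $(g,A,\beta)$ such that $A$ is Yang--Mills, $\tau_j\equiv0$ for $j<N$, and $\tau_N$ is a section of $Y_k^g$ but not of $Y^g_{k+1}$. If a triple violates the theorem, then some $\tau_N$ is non-zero by Lemma~\ref{L:UC}. By Lemma~\ref{L:Y0} the triple lies in some $\Sigma_{N,k}$. It thus suffices to show that each $(g,A,\beta)\in\Sigma_{N,k}$ has a neighbourhood in $\Sigma_{N,k}$ with nowhere dense projection to $\Rc(M)$.

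Fix $s>N+n$, and consider $\gamma$ and $a$ of class $H^{s+2}$. The image of the elliptic operator $\dv_Ad_A$ has a finite-dimensional complement $S_0$ consisting of smooth sections. By the implicit function theorem, every connection near $A$ is gauge equivalent to $A+a$ with $a$ small and $\dv_Aa\in S_0$. This does not require $K$ to be compact. Let $S_1$ be a finite-dimensional space containing $d_AS_0$ and a complement to the image of $L_A$. For $\beta'$ in the finite-dimensional space of invariant forms, put
\begin{align*}
f(\gamma,a,\beta')&=\dv_{A+a}(\omega_\gamma F_{A+a})+d_A\dv_Aa\ \in H^s/S_1,\\
\Theta(\gamma,a,\beta')&=\mathrm{pr}_\gamma\,\tau_N(g+\gamma,A+a,\beta+\beta')\ \in C^0.
\end{align*}
Here $\mathrm{pr}_\gamma$ is the $g$-orthogonal projection with kernel $Y_k^{g+\gamma}$. Both maps are smooth, and after gauge fixing both vanish at all nearby points of $\Sigma_{N,k}$. The derivative of $f$ in $(a,\beta')$ at $0$ is Fredholm and onto.

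We claim that $d\Theta(0)$ has infinite rank on $\ker df(0)$. Suppose not, and complexify. By Lemma~\ref{L:Symbol}(1), the vectors $(m_h,a_h,0)$ differ from elements of $\ker df(0)$ by terms tending to zero. By Lemma~\ref{L:Symbol}(2), the images of these elements under $d\Theta(0)$ are $e^{i\xi\cdot z/h}\tilde\sigma(z)+o(1)$ in $C^0$, where
\[
\tilde\sigma(o)=\mathrm{pr}_0\,D_{i\xi,m(o)}\tau_N(o)+\ell(m(o)).
\]
The term $\ell$ comes from differentiating $\mathrm{pr}_\gamma$, and does not depend on $\xi$. These images are bounded and tend weakly to zero in $L^2$. As they lie in a finite-dimensional space, they tend to zero uniformly, so $\tilde\sigma=0$. Subtracting the resulting identities for $\xi$ and $\xi'$, we find $D\tau_N(o)\in Y_k$ for all $D\in\Dc$. Since $o$ is arbitrary, $\tau_N$ is a section of $Y_{k+1}^g$. This contradiction proves the claim.

Choose $d$ larger than the index of $\partial_{(a,\beta')}f(0)$. By the claim there is a bounded linear map $Q:C^0\to\R^d$ such that $(f,Q\Theta)$ has surjective differential at $0$. Its derivative in $(a,\beta')$ has negative index, so it is not onto at any nearby point. Lemma~\ref{L:Sard} now shows that the smooth $\gamma$ for which $(f,Q\Theta)$ has a zero near $0$ form a nowhere dense set.
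\end{proof}

\subsection{Non-degeneracy along the holonomy group}

Let $A$ be a Yang--Mills $G$-connection without instanton summand. It reduces to the closure $H$ of its holonomy group, and $\hol(A)$ is an $H$-invariant ideal of $\hf$. Put $\ssf=[\hol(A),\hol(A)]$, and let $\cf$ be the centraliser of $\hol(A)$ in $\gf$. We obtain orthogonal splittings of $H$-modules
\begin{equation}\label{eq:Split}
\hf=\ssf\oplus(\cf\cap\hf),\qquad\gf=\ssf\oplus\cf\oplus V,
\end{equation}
which $J_A$ preserves. The centraliser of $\hol^\pm(A)$ is a parallel subbundle on which $F^\pm$ acts trivially. As there is no instanton summand, it is flat, and so it equals $\cf$. Hence Lemma~\ref{L:Affine} applies to $W=\ssf$ and to $W=V$.

On $\cf$ we have $J_A=d_A^*d_A$. The Jacobi fields with values in $\cf$, modulo exact ones, therefore form $H^1(M;\cf_A)$. This proves the `only if' in part (1) of the Main Theorem.

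\begin{thm}\label{T:Tangential}
For generic $g$, every $A$ as above with $H^1(M;\cf_A)=0$ is non-degenerate as an $H$-connection.
\end{thm}
\begin{proof}
There are countably many choices of $H$, of the semisimple ideal $\ssf$, and of the bundle. By Lemma~\ref{L:Families}(1), it suffices to show that $A$ is transverse when $g$ satisfies the conclusion of Theorem~\ref{T:Stress} for all the groups $K=H\ltimes\ssf$.

Let $b\in\Omega^1(\hf)$ be a Jacobi field with $\langle d_Ab,m\cdot F\rangle\equiv0$ for all $m$. Its component in $\cf\cap\hf$ is closed, hence exact, so we may assume that $b\in\Omega^1(\ssf)$. Write $\kf=\hf\oplus\varepsilon\ssf$ with $\varepsilon^2=0$, and put
\[
\beta(x+\varepsilon y,x'+\varepsilon y')=\langle x,y'\rangle+\langle y,x'\rangle.
\]
The connection $A+\varepsilon b$ has curvature $F+\varepsilon d_Ab$. It is Yang--Mills, and its stress tensor $T_\beta$ vanishes. By Theorem~\ref{T:Stress}, the subspace $W_1\subseteq\ssf$ of Lemma~\ref{L:Affine} is orthogonal to $\hol^-(A)$. The ideal $\hol^-(A)$ has trivial centraliser in $\ssf$, so it contains $\ssf$. Hence $W_1=0$, and $b$ is exact.
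\end{proof}

\subsection{Non-degeneracy in the normal directions}

Jacobi fields with values in $V$ do not change the stress tensor to first order, so we go to second order.

\begin{thm}\label{T:Normal}
Fix a principal $H$-bundle and an orthogonal representation $V$ of $H$. For generic $g$ the following holds. If $A$ is a non-degenerate Yang--Mills $H$-connection, and neither $\hol^+(A)$ nor $\hol^-(A)$ annihilates a non-zero vector of $V$, then every $b\in\Omega^1(V)$ with $J_Ab=0$ is $d_A$-exact.
\end{thm}
\begin{proof}
We use the double extension of Medina and Revoy~\cite{MR}. Fix an invariant inner product on $\hf$. For $v,v'\in V$, define $[v,v']\in\hf$ by $\langle[v,v'],x\rangle=\langle xv,v'\rangle$. Then $\kf=\hf\oplus\varepsilon V\oplus\varepsilon^2\hf$, with $\varepsilon^3=0$, is the Lie algebra of a semidirect product $K$ of $H$ with a simply connected nilpotent group. It carries the non-degenerate invariant form
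\[
\beta(x+\varepsilon v+\varepsilon^2y,\ x'+\varepsilon v'+\varepsilon^2y')=\langle x,y'\rangle+\langle v,v'\rangle+\langle y,x'\rangle.
\]
The Yang--Mills $K$-connections $\mathbb A=A+\varepsilon b+\varepsilon^2c$ are thus the critical points of
\[
\mathcal S(g,A,b,c)=\int_M\beta(F_{\mathbb A},F_{\mathbb A})\,d\mathrm{vol}_g=\int_M\big(2\langle d_A^*F_A,c\rangle+\langle J_Ab,b\rangle\big)\,d\mathrm{vol}_g.
\]

Consider one of the families $(A(g))_{g\in\Oc}$ of Lemma~\ref{L:Families}(2). The kernel of $L_{A(g)}$ on $\Omega^1(V)$ consists of the divergence free solutions of $J_{A(g)}b=0$. Its dimension is upper semicontinuous, hence locally constant on an open dense subset of $\Oc$. Let $g$ lie in this subset and satisfy the conclusion of Theorem~\ref{T:Stress} for $K$. Suppose that $A=A(g)$ satisfies the hypothesis, and let $b\in\ker L_A$. It suffices to show that $b$ is exact.

The derivative in $A$ of $\int\langle J_Ab,b\rangle$ vanishes on the image of $d_A$, by gauge invariance and $J_Ab=0$. Since $A$ is non-degenerate, the Fredholm alternative provides a smooth $c\in\Omega^1(\hf)$ with $\partial_A\mathcal S(g,A,b,c)=0$. Also $\partial_b\mathcal S=\partial_c\mathcal S=0$, so $\mathbb A$ is Yang--Mills.

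Along any line $g_t=g+tm$, the kernel has constant dimension for small $t$. So $b$ extends to a smooth family $b_t\in\ker L_{A(g_t)}$, and
\[
\mathcal S(g_t,A(g_t),b_t,c)=0.
\]
Differentiating at $t=0$ gives $\partial_g\mathcal S=0$, that is, $T_\beta(\mathbb A)=0$.

Now let $v\in W_1=\hol(A,b)\cap V$. By Lemma~\ref{L:Affine} there are elements $\varepsilon v+\varepsilon^2y^\pm$ in $\hol^\pm(\mathbb A)$. Their $\beta$-pairing is $|v|^2$, and it vanishes by Theorem~\ref{T:Stress}. Hence $W_1=0$, and $b$ is exact.
\end{proof}

In view of the splitting~\eqref{eq:Split}, Theorems~\ref{T:Tangential} and~\ref{T:Normal} complete the proof of part (1) of the Main Theorem.

\subsection{Algebraic independence of energies}

\begin{lem}\label{L:Independent}
For generic $g$, the stress tensors of connections $A_1,\ldots,A_k$ as in part (2) of the Main Theorem are linearly independent over $\R$.
\end{lem}
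\begin{proof}
Let $A=(A_1,\ldots,A_k)$, with structure group $K=\prod G_i$. The projection of $\hol(A)$ to $\gf_i\oplus\gf_j$ maps onto both simple factors. It is therefore everything, or the graph of an isomorphism. A graph would be a parallel isomorphism of adjoint bundles, which is excluded. A subalgebra of a product of simple Lie algebras which maps onto every pair of factors is the whole product, so $\hol(A)=\kf$. The ideals $\hol^\pm(A)$ project non-trivially to every factor, so they also equal $\kf$.

A linear relation between the stress tensors says that $T_\beta(A)=0$, where $\beta$ is the corresponding combination of the Killing forms. By Theorem~\ref{T:Stress}, $\beta=0$.
\end{proof}

\begin{proof}[Proof of part (2) of the Main Theorem]
Take $k$ of the families in Lemma~\ref{L:Families}(2), on the intersection $\Oc$ of their domains, and let $E:\Oc\to\R^k$ be given by their energies. As the connections are critical points, the components of $dE$ are given by their stress tensors. The set where $dE$ is onto is open, and $E$ is an open map on it. So for each non-zero polynomial $p$ with rational coefficients, the set of $g\in\Oc$ at which $dE$ is onto and $p(E(g))=0$ is nowhere dense.

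Let $g$ lie outside these countably many sets, and satisfy part (1) and Lemma~\ref{L:Independent}. Connections $A_i$ as in part (2) have $\cf_{A_i}=0$, so they are non-degenerate and belong to such families. By Lemma~\ref{L:Independent}, $dE$ is onto at $g$. Hence $p(E(g))\neq0$ for every $p$.
\end{proof}

\end{document}
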